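\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{On the cylindrical singularities of arbitrary nullity\\ formed by mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We study a fixed space-time neighborhood of a singularity of mean curvature flow modelled on $\R^k\times\Sp^m$, for all $k,m\ge1$, without any Type I, convexity or symmetry assumption. Let $d$ be the nullity of the quadratic term in the normal form. We prove that there are only two possibilities. Either the nearby singular set is a real analytic $d$-dimensional submanifold of one time slice, or it is tangent to the critical set of a nonzero homogeneous polynomial in $d$ variables. In particular, a singularity of nullity one is isolated or lies on an analytic arc, whatever the dimension of its axis. The main new range is $0<d<k$, where the rescaled flow converges only logarithmically in $|t|$.

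\tableofcontents

\section{Introduction}
Consider hypersurfaces $M_t\subset\R^{n+1}$ of finite entropy moving by mean curvature flow (MCF). Suppose that the origin of space-time is singular, and that a tangent flow there is a multiplicity one shrinking cylinder $\R^k\times\Sp^m$, with $k+m=n$ and $k,m\ge1$. Colding and Minicozzi \cite{CM15} proved that this cylinder is unique. Our aim is to locate the other singular points in a fixed neighborhood.

Put $\tau:=-\log|t|$. On compact sets, $|t|^{-1/2}M_t$ is the graph of a function $u(y,\omega,\tau)$ over $\R^k\times\Sp^m_{\sqrt{2m}}$. By a theorem of Sun and Xue \cite{SX}, after a rotation,
\begin{equation}\label{normal}
u=\frac{\sqrt{2m}}{4\tau}\sum_{i=1}^{\ell}(y_i^2-2)+O(\tau^{-4/3})
\end{equation}
for some $0\le\ell\le k$. We call $d:=k-\ell$ the \emph{nullity}. There are three regimes.
\begin{itemize}
\item[(1)] If $d=0$ the singularity is nondegenerate. It is isolated in space-time \cite{SWX1}.
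\item[(2)] If $d=k$ the convergence is exponential in $\tau$. For $\R\times\Sp^3$ and Type I flows, Gang \cite{G} extracted a sequence of coefficients $d_3,d_4,\dots$. He showed that the singularity is isolated if one of them is nonzero, and conjectured that otherwise a whole curve becomes singular at once.
\item[(3)] If $0<d<k$ the flow pinches like a nondegenerate neck in $\ell$ directions and is degenerate in the others. This regime occurs only for $k\ge2$. Gang singles it out as a new difficulty and leaves it open.
\end{itemize}
Theorem \ref{main} below gives one dichotomy that covers (2) and (3) in every dimension.

We explain the idea. Split the axial variable as $x=(x',z)\in\R^\ell\times\R^d$, and let $\sqrt{2mw}$ be the radius of the cross-section over $x$. We will find that
\[
w\approx T(z)-t+\frac{|x'-\beta(z)|^2}{2\tau},
\]
so $T(z)$ is the time at which the neck over $z$ is predicted to pinch. One wants to show that $T$ either has a leading Taylor term or vanishes identically. For this we let $z$ be complex. In regime (3) there are three difficulties.

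First, $T$ is hidden under corrections of size $|t|/\tau$, which are not summable over the scales. We make $x'$ complex as well, in a strip of width comparable to $\sqrt{|t|\tau}$. Cauchy's inequality then turns diffusion along the axis into a perturbation of relative size $1/\tau$, and a normal form transformation removes its leading effect on $T$.

Second, the strip shrinks to nothing, while continuation in $z$ requires contours of fixed size. These contours cross the whole cusp left behind by the neck. We control the cusp on one contour at a time, using the fact that its points have almost no time left to move.

Third, the flow extends only to wedge-shaped complex domains, for which there is no three circles theorem. We therefore compare it with an approximate solution that can be defined on any domain. The two remain extremely close up to the rescaled time $\tau^{1+1/100}$, and this is long enough.

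We now discuss earlier work. The alternative between finite and infinite order goes back to Herrero and Vel\'azquez \cite{HV} for the semilinear heat equation, and degenerate necks were constructed in \cite{AV}. For that equation, Zaag \cite{Za} and Ghoul, Nguyen and Zaag \cite{GNZ} proved $C^2$ regularity of the blowup set in the analogue of regime (3), assuming that it is a manifold. For MCF, Colding and Minicozzi \cite{CM16} proved rectifiability of the singular set. Sun, Wang and Xue \cite{SWX2} showed that the points of regime (2) lie in $C^{2,\alpha}$ submanifolds, and that those of regime (3) have dimension at most $k-1$.

The closest work is that of Fang, Han and Wang \cite{FHW}. For closed mean convex flows and $k=1$, they prove that a neck is isolated or lies on a real analytic arc. They also report a related theorem of Sun, Wang and Xue for $k=1$. Several ingredients used below appear in \cite{FHW}: support functions of cross-sections, holomorphic extension in the axial variables, predicted extinction times with a maximal choice of complex radii, and the use of the bowl soliton to exclude singular points. Their complex analysis concerns exponential convergence, and our case $d=k$ should be seen as an extension of their theorem along their lines. The main contribution here is regime (3). Obtaining analyticity by varying a parameter in the equation is a device of Angenent \cite{An}. Analyticity of the ambient metric cannot be dispensed with, by the examples of Tsiamis \cite{Ts}.

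The best statement one could hope for is that the nearby singular set always lies in one time slice. We prove this except in one case, which remains open: $d\ge2$, the order is finite, and the leading polynomial has a nonzero real critical point. In that case we determine only the directions from which singular points can approach.

Section \ref{s:main} states the results. Section \ref{s:reform} reduces them to four propositions, and Section \ref{s:proof} derives the theorem from these. The propositions are proved in Sections \ref{s:est} and \ref{s:cont}. The appendices contain the derivation of the equation and the linear theory.

We write $D$ and $D'$ for derivatives in $x$ and $x'$, and $\nabla$, $\Delta_\omega$ for derivatives on $\Sp^m$. We fix $\alpha=1/2$, and $\|\cdot\|$ is the norm of $C^{2,\alpha}(\Sp^m)$. Products of complex vectors are bilinear. If $\ell=0$ the variable $x'$ is absent.

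\section{Main Theorem}\label{s:main}
The flow is a unit-regular, cyclic mod 2, integral Brakke flow of finite entropy, defined for $t$ near $0$. A smooth closed embedded flow has such a continuation past its first singular time. We denote the space-time singular set by $\mathcal S$, and points of space-time by $(x',z,X,t)\in\R^\ell\times\R^d\times\R^{m+1}\times\R$.

\begin{theorem}\label{main}
Suppose that the origin is a cylindrical singularity of nullity $d\ge1$, normalized as in \eqref{normal}. Then exactly one of the following holds.
\begin{itemize}
\item[(A)] \emph{Infinite order.} There are real analytic maps $\beta,\Gamma$, defined near $0\in\R^d$, such that in a space-time neighborhood of the origin
\[
\mathcal S=\{(\beta(z),z,\Gamma(z),0)\}.
\]
All these points are modelled on $\R^k\times\Sp^m$.
\item[(B)] \emph{Finite order.} There is a real homogeneous polynomial $P\not\equiv0$ on $\R^d$, of degree $N\ge3$, such that points of $\mathcal S$ tending to the origin satisfy
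\begin{equation}\label{cone}
|x'|+|X|=o(|z|),\qquad t=o(|z|^N),\qquad DP(z)=o(|z|^{N-1}).
\end{equation}
In particular the origin is isolated in $\mathcal S$ if $P$ has no nonzero real critical point.
\end{itemize}
Set $P=0$ and $N=\infty$ in case (A). In both cases there are $c>0$ and, for small $t<0$, real analytic maps $\beta_t$ such that over the region
\[
|z|\le c|t|^{1/N},\qquad |x'-\beta_t(z)|\le\tfrac12|t|^{\frac12}\tau^{\frac12+\frac1{100}},
\]
$M_t$ contains a smooth tube with asymptotically round cross-sections of radius $R$, where
\begin{equation}\label{profile}
R^2=2m\Big(|t|+P(z)+\frac{|x'-\beta_t(z)|^2}{2\tau}\Big)(1+o(1))\quad\text{as }(z,t)\to0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(1)] Near a cylindrical singularity of nullity one, $\mathcal S$ is either that single point or a real analytic arc in one time slice.
\item[(2)] Among the cylindrical singularities of nullity $d\ge1$, those of finite order form a set of parabolic Hausdorff dimension at most $d-1$.
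\item[(3)] Suppose the flow starts from a closed smooth hypersurface, and every singularity is spherical or cylindrical of nullity at most one. Then $\mathcal S$ consists of finitely many points and closed analytic curves, each in one time slice.
\item[(4)] For a closed mean convex flow in $\R^4$, singular points with distinct times can accumulate only at a point modelled on $\R^2\times\Sp^1$, of nullity two and finite order, whose polynomial $P$ has a repeated real linear factor.
\end{itemize}
\end{corollary}

In the setting of \cite{G}, compare \eqref{profile} with Part B of Theorem 2.2 there. One finds that $N$ is the first index with $d_N\ne0$, and $6P=d_Nz^N$. If all the coefficients vanish, we are in case (A). This is the geometric conclusion conjectured there. We make no claim about the convergence of the particular series in that conjecture.

We use the following known facts.
\begin{itemize}
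\item[(F1)] The expansion \eqref{normal} holds in every $C^p$ norm on compact sets. This follows by interpolation from the smooth convergence and \cite[Theorem 1.2]{SX}, which gives the error $O(\tau^{-3/2})$ in $H^1$ on compact sets.
\item[(F2)] Singular points have Gaussian density at least a dimensional constant greater than $1$ \cite{Wh}. Moreover pseudolocality \cite{INS} has the following standard consequence. For each $\delta>0$ there is $K$ with this property. Suppose that $M_{t_0}\cap B_{KR}(p)$ is a multiplicity one graph of scale-invariant $C^{2,\alpha}$ norm at most $1/K$ over a cylinder of radius $R$ whose axis passes through $p$. Then in $B_{R/\delta}(p)$ the flow is smooth and $\delta$-close in $C^{2,\alpha}$ to the shrinking cylinder, for $0\le 2m(t-t_0)\le(1-\delta)R^2$.
\item[(F3)] Suppose the rescalings of an ancient unit-regular integral Brakke flow of finite entropy converge to a multiplicity one cylinder as $t\to-\infty$, on compact sets at the rate $|t|^{-c}$ for some $c>0$. Then the flow is a shrinking round cylinder or a bowl soliton times a Euclidean factor \cite[Theorems 1.4 and 1.5]{BL}.
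\end{itemize}

\section{Reformulation of Theorem \ref{main}}\label{s:reform}

\subsection{The governing equation}
Where the cross-sections of $M_t$ over $x\in\R^k$ are strictly convex, let $h(x,\omega,t)$, $\omega\in\Sp^m$, be their support function. Put $B:=\nabla^2h+hI$, and let $(G^{ij})$ be the inverse of $I+Dh\otimes Dh$. We show in Appendix \ref{a:eq} that MCF becomes
\begin{equation}\label{eq}
h_t=\cF[h]:=G^{ij}\big(h_{ij}-\langle B^{-1}\nabla h_i,\nabla h_j\rangle\big)-\tr B^{-1}.
\end{equation}
This also makes sense when $h$ is holomorphic in $x$. We decompose
\begin{equation}\label{dec}
h=\gamma\cdot\omega+R\,(e_A+\varphi),\qquad A:=D\gamma,\qquad e_A:=(1+A^T\omega\cdot A^T\omega)^{1/2},
\end{equation}
where $\gamma,R$ are independent of $\omega$, and $\varphi$ is orthogonal to $1,\omega_1,\dots,\omega_{m+1}$. A tilted round cylinder corresponds to $\varphi=0$ with $A,R$ constant in $x$. We set
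\[
w:=R^2/2m,\qquad E:=w_t+1 .
\]

\subsection{Chains of complex domains}
Let $\theta:=1/100$, $\kappa:=1/(20m)$ and $r_j:=e^{-j/2}$. We fix a small dimensional constant $\epsilon$. Then we take a large number $\bar\sigma$, and then a large integer $j_0$. The constants $C_0,C_1,\dots$ are dimensional. The constants $C,c$ may also depend on $\epsilon$ and on the flow, but not on $\bar\sigma$, $j_0$ or $j$. From now on, unless a limit is specified, $o(1)$ denotes a quantity that becomes uniformly as small as we wish when $\bar\sigma$ and $j_0$ are large.

On $\C^d$ we use the norm $|z|_*:=|\re z|+\epsilon^{-1}|\im z|$, with open balls $\DD(\rho)$. A \emph{step} $j$ consists of
\begin{itemize}
\item a time interval $I_j=[t_j,t_{j+1}]$ of length between $0.6r_j^2$ and $0.66r_j^2$;
\item three lengths $s_j=\sigma_jr_j$, $L_j$ and $\mu_j$;
\item an open set $Z_j\subset\C^d$ and a holomorphic map $\beta_j:Z_j\to\C^\ell$.
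\end{itemize}
Let $Z_j^q$ be the set of points whose $|\cdot|_*$-distance from $\C^d\setminus Z_j$ exceeds $q\mu_j$. With $\xi:=x'-\beta_j(z)$ and $0\le q\le1$, define
\[
\cD_j^q:=\big\{x:\ z\in Z_j^q,\ |\re\xi|<(1-\tfrac q4)L_j,\ |\im\xi|<(1-\tfrac q4)\epsilon s_j\big\},\qquad \cD_j:=\cD_j^0 .
\]
We use two kinds of steps.
\begin{itemize}
\item A \emph{box step} centered at a real point $(x'_*,z_*)$ has $\bar\sigma\le\sigma_j\le\sqrt j$, $L_j=\sigma_j^{6\theta}s_j$, $\mu_j=L_j/4$, $\beta_j\equiv x'_*$ and $Z_j=z_*+\DD(L_j)$.
\item A \emph{long step} has $\sigma_j=\sqrt j$, $L_j=j^\theta s_j$, $\mu_j=j^{2\theta}s_j$ and any $Z_j\subset Z_{j-1}^1$. The map $\beta_j$ is given by Proposition \ref{p:T}.
\end{itemize}
A \emph{chain} is a sequence of consecutive steps with
\[
\cD_{j+1}\subset\cD_j^1,\qquad s_{j+1}\le e^{\kappa-1/2}s_j,\qquad \sum_j\sigma_j^{-5/2}=o(1).
\]
Its first step $j_0$ is always a box centered at $0$, with $\sigma_{j_0}=\bar\sigma$ and $t_{j_0}=-r_{j_0}^2$, and $h(\cdot,t_{j_0})$ is always the function in Proposition \ref{p:cont}(a). We will have $|D\beta_j|=o(1)$ on $Z_j^{1/8}$. Hence for fixed $\frac18\le q<q'$, the set $\cD_j^q$ contains the ball of radius $cs_j$ about each point of $\cD_j^{q'}$. We use Cauchy's inequality on these balls without further comment.

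In step $j$ put
\[
\bar w_j:=r_j^2-(t-t_j)+\frac{|\re\xi|^2}{2j},\qquad \nu:=\frac{|R|}{s_j}.
\]
When $|w|\asymp\bar w_j$ we have $\nu\le C\sigma_j^{6\theta-1}$ everywhere, and $\nu\asymp\sigma_j^{-1}$ where $|\xi|\le Cs_j$. Holomorphic will mean holomorphic in $x$ with values in $C^{2,\alpha}(\Sp^m)$. We say that
\begin{itemize}
\item $h$ is \emph{good} at step $j$ if $h(\cdot,t_j)$ is holomorphic on $\cD_j$, with
\[|A|\le\epsilon,\qquad\|\varphi\|\le\nu,\qquad|w/\bar w_j-1|\le2\epsilon;\]
\item $h$ is \emph{tame} in step $j$ if for $t\in I_j$ it is holomorphic on $\cD_j^{1/2}$, Lipschitz in $t$, and
\[|A|+\|\varphi\|+|w/\bar w_j-1|\le C_0\epsilon,\qquad |R|\,\|h_t-\cF[h]\|_{C^\alpha}\le\nu^3;\]
\item $h$ \emph{represents the flow} on $\cD_j^q$ if, over its real points and within $|X-\gamma|<(1-\frac q4)s_j$, $M_t$ is exactly the multiplicity one hypersurface with support function $h$.
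\end{itemize}

\subsection{Four propositions}
The first proposition continues the flow by one step.

\begin{proposition}\label{p:cont}
(a) At $t_{j_0}$ the support function of the flow extends holomorphically to $\cD_{j_0}$, represents the flow there, and satisfies $\|h-\sqrt{2m}\,r_{j_0}\|\le\bar\sigma^{-10}r_{j_0}$.

(b) Suppose that $h$ represents the flow, is good at all steps up to $j$, and is tame in the steps before $j$. Suppose also that in every long step $Z_i$ is a $|\cdot|_*$-ball with real center. Then $h$ continues to a solution of \eqref{eq} that is tame in step $j$ and represents the flow on $\cD_j^{1/2}$.
\end{proposition}

The next two propositions improve the bounds. They apply to any tame function.

\begin{proposition}\label{p:est}
If $h$ is tame in all steps up to $j$, then on $\cD_j^{3/4}\times I_j$
\begin{equation}\label{est}
|A|=o(1),\quad \|\varphi\|+|E|+|R\gamma_t|\le C\nu^2,\quad |wA_t|\le C\nu^3,\quad |D^3w|\le C\nu^2r_j^2s_j^{-3}.
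\end{equation}
\end{proposition}

Long steps always follow a box step $j_1$ centered at $0$, with $\sigma_{j_1}=\sqrt{j_1}$, at which
\begin{equation}\label{start}
w(x,t_j)=r_j^2+\frac{x'\cdot x'}{2j}+o(r_j^2)\quad\text{on }\cD_j
\end{equation}
holds for $j=j_1$.

\begin{proposition}\label{p:T}
Let $j\ge j_1$, let the steps $j_1<i\le j$ be long, and let $h$ be good and tame in all steps up to $j$. For $z\in Z_j^1$, the function $w(\cdot,z,t_{j+1})$ has a unique critical point $\beta_{j+1}(z)$ within $\epsilon s_j/2$ of $\beta_j(z)$. There is a holomorphic function $T_{j+1}$ on $Z_j^1$, given by the explicit formula \eqref{defT}, such that at $(\beta_{j+1}(z),z,t_{j+1})$
\begin{equation}\label{atcrit}
D'^2w=j^{-1}(I+o(1)),\qquad T_{j+1}=t_{j+1}+w+O(r_j^2/j).
\end{equation}
We have $\beta_{j_1+1}=o(s_{j_1})$, and for $j>j_1$
\begin{equation}\label{incr}
|\beta_{j+1}-\beta_j|\le Cs_j/j,\qquad |T_{j+1}-T_j|\le C\eta_jr_j^2,\qquad \eta_j:=j^{-1-4\theta}.
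\end{equation}
If step $j+1$ is long, then on $\cD_{j+1}$
\begin{equation}\label{wform}
w(x,t_{j+1})=T_{j+1}(z)-t_{j+1}+\frac{\xi\cdot\xi}{2(j+1)}+o(\bar w_{j+1}),
\end{equation}
and $h$ is good at step $j+1$ provided that $|T_{j+1}-t_{j+1}-r_{j+1}^2|\le\epsilon r_{j+1}^2$ on $Z_{j+1}$.
\end{proposition}

The last proposition gives an approximate continuation when $Z_j$ has arbitrary shape.

\begin{proposition}\label{p:approx}
Suppose that $\hat h$ is good at a long step $j$, with domain $\hat\cD_j$ and data $\hat Z_j,\hat\beta_j$. Then $\hat h$ has a continuation that is tame in step $j$, with the following property. Let $h$ be a solution of \eqref{eq} that is good and tame in another long step with the same time interval, and suppose $|\beta_j-\hat\beta_j|\le r_j$ on $Z_j\cap\hat Z_j$. Then on $(\cD_j^{3/4}\cap\hat\cD_j^{3/4})\times I_j$
\begin{equation}\label{track}
\|h-\hat h\|\le j^C\sup_{\cD_j\cap\hat\cD_j}\|(h-\hat h)(\cdot,t_j)\|+\exp(-cj^{1+2\theta}).
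\end{equation}
\end{proposition}

\section{Proof of Theorem \ref{main} assuming Propositions \ref{p:cont}--\ref{p:approx}}\label{s:proof}

\subsection{Construction of the main chain}\label{ss:chain}
Suppose that $h$ is tame up to step $j$ and that step $j+1$ is a box. Then \eqref{est} shows that on $\cD_{j+1}$
\begin{equation}\label{taylor}
\big|w(\cdot,t_{j+1})-\text{its second order Taylor polynomial at the center}\big|\le C\sigma_j^{30\theta-2}r_j^2=o(r_j^2).
\end{equation}

First take $t_j=-r_j^2$ and boxes centered at $0$, with $\sigma_j=\min\{\sqrt j,\bar\sigma e^{\kappa(j-j_0)}\}$. By (F1), on $|x|\le Cr_j$,
\[
r_j^{-2}w(r_jy,t_j)=1+\frac{|y'|^2-2\ell}{2j}+O(j^{-4/3})\quad\text{in }C^2 .
\]
Since $L_j^2\le j^{1+6\theta}r_j^2$, \eqref{taylor} gives \eqref{start}. Together with \eqref{est} this makes $h$ good. So Propositions \ref{p:cont} and \ref{p:est} continue this chain forever, and \eqref{start} holds for all $j$.

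The \emph{main chain} follows this one up to a step $j_1$ with $\sigma_{j_1}=\sqrt{j_1}$. It then continues with long steps, with $t_j=-r_j^2$ and $Z_j=\DD(\rho_j)$, where $\rho_{j_1}:=L_{j_1}$ and
\begin{equation}\label{rule}
\rho_{j+1}:=\max\big\{\rho\le\rho_j-\mu_j:\ |T_{j+1}|\le\epsilon r_{j+1}^2\text{ on }\DD(\rho)\big\}.
\end{equation}
We claim that
\begin{equation}\label{lower}
\rho_j\ge\rho^\circ_j:=\tfrac12j^{3\theta}s_j,\qquad \beta_j=o(s_j)\text{ on }\DD(\rho_j^\circ).
\end{equation}
Suppose this holds for $j$. Then $\rho^\circ_{j+1}\le\rho_j-\mu_j$. On the convex set $\{z\in\DD(\rho^\circ_{j+1}),\ |x'|<\epsilon s_{j+1}/2\}$, the two chains give the same holomorphic function $h(\cdot,t_{j+1})$. By \eqref{start} and Cauchy's inequality, the critical point is $o(s_{j+1})$ there. By \eqref{atcrit}, $T_{j+1}=o(r_{j+1}^2)$ there. This proves \eqref{lower} for $j+1$.

Consequently the main chain is infinite, and $h$ is good and tame in all its steps. The maps $\beta_j$ and $T_j$ are real at real points. We call $j$ \emph{active} if $\rho_j<\rho_{j-1}-\mu_{j-1}$. For active $j$ we have $\sup_{Z_j}|T_j|=\epsilon r_j^2$.

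Let $N$ be the least positive integer for which $r_j^2/\rho_j^N$ does not tend to $0$, or $N=\infty$ if there is none. By \eqref{lower}, $N\ge3$.

\subsection{The case of finite order}
\begin{lemma}\label{l:finite}
If $N<\infty$, there is a real homogeneous polynomial $P\not\equiv0$ of degree $N$ such that, as $j\to\infty$,
\[
\rho_j^{-N}\sup_{Z_j}|T_j-P|\to0,\qquad \epsilon r_j^2\rho_j^{-N}\to\sup_{\DD(1)}|P| .
\]
\end{lemma}
\begin{proof}
Put $b_j:=r_j^2\rho_j^{-N}$, so that $b_j\rho_j\to0$. Let $\Pi$ denote the Taylor polynomial at $0$ of degree $N-1$. Since $|T_j|\le\epsilon r_j^2$ on $Z_j$, Cauchy's inequality gives $\Pi T_j\to0$. Hence for $j>j_2>j_1$
\begin{equation}\label{split}
T_j=(1-\Pi)T_{j_2}+\sum_{j_2\le i<j}(1-\Pi)(T_{i+1}-T_i)-\sum_{i\ge j}\Pi(T_{i+1}-T_i).
\end{equation}
By \eqref{incr}, on $Z_j$ the two sums are bounded by
\begin{equation}\label{sums}
C\rho_j^N\Big(\sum_{j_2\le i<j}\eta_ib_i+\sum_{i\ge j}\eta_ib_i\frac{\rho_i}{\rho_j}\Big).
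\end{equation}

Suppose that $b_j$ is unbounded. For small $\delta>0$ let $j$ maximize $b_i\rho_i/(\rho_i+\delta)$. As $\delta\to0$, both $j$ and $b_j$ tend to infinity. Maximality gives $b_i\le b_j$ for $i<j$, and $b_i\rho_i\le b_j\rho_j$ for $i>j$. In particular $\rho_j\le e^{-1/N}\rho_{j-1}$. Since $\mu_i/\rho_i\to0$, $j$ is active. Now \eqref{split} and \eqref{sums} give
\[
\epsilon b_j\le C(j_2)+Cb_j\sum_{i\ge j_2}\eta_i ,
\]
which is impossible if $j_2$ was chosen large.

So $b_j$ is bounded. By \eqref{incr}, the terms of degree $N$ of $T_j$ converge to some $P$. Letting $j\to\infty$ and then $j_2\to\infty$ in \eqref{split} proves the first assertion. It follows that $\liminf\epsilon b_j\ge\sup_{\DD(1)}|P|$, and that $\epsilon b_j\to\sup_{\DD(1)}|P|$ along active $j$. For large inactive $j$ we have $b_j\le b_{j-1}/2$. Since $b_j\not\to0$, the second assertion follows, and $P\not\equiv0$.
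\end{proof}

\subsection{The case of infinite order}
\begin{lemma}\label{l:flat}
If $N=\infty$, then $\rho_\infty:=\lim\rho_j>0$.
\end{lemma}
\begin{proof}
The hypothesis says that $j^{-1}\log\rho_j\to0$. Fix a large $J$.

\emph{Step 1: domains with a three circles theorem.} For $u\ge0$ let $\Omega(u)$ be the set of all points $f(\zeta)$ with $|\zeta|<e^{-u}$, where $f$ is a holomorphic map from the unit disc to $Z_J$ with $f(0)=0$. Thus $\Omega(0)=Z_J$. Put $\phi(u):=u+C\min\{1,u^c\}$. We need three properties.
\begin{itemize}
\item[(i)] $\DD(e^{-\phi(u)}\rho_J)\subset\Omega(u)\subset\DD(Ce^{-u}\rho_J)$.
\item[(ii)] For $0<\delta\le1$, $\Omega(u)$ contains the $c\delta e^{-u}\rho_J$-neighborhood of $\Omega(u+\delta)$.
\item[(iii)] If $F$ is holomorphic on $\Omega(u_0)$, then $\log\sup_{\Omega(u)}|F|$ is convex for $u>u_0$.
\end{itemize}
The second inclusion in (i) is the Schwarz lemma. Linear discs give the first one when $u$ is bounded below. For small $u$, take $z\in\DD((1-\delta)\rho_J)$. In the convex planar domain $Z_J\cap\C z$, the hyperbolic length of $[0,z]$ is at most $C\log(2/\delta)$. So the Riemann map shows that $z\in\Omega(c\delta^C)$.

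For (ii), apply Harnack's inequality to the supporting functionals of $Z_J$ composed with $f$. This gives $\Omega(\delta)\subset\DD((1-c\delta)\rho_J)$. Hence $\zeta\mapsto f(e^{-\delta}\zeta)+\zeta v$ is an admissible disc whenever $|v|<c\delta\rho_J$. Any point of $\Omega(u+\delta)$ can be written as $f(\zeta)$ with $\frac12<e^{u+\delta}|\zeta|<1$, and (ii) follows. Property (iii) is Hadamard's theorem for each $F\circ f$.

\emph{Step 2: an approximate chain.} Let $\hat h=h$ up to time $t_J$. For $J\le j\le J^{1+\theta}$ continue $\hat h$ by Proposition \ref{p:approx}, using long steps with $\hat Z_j=\Omega(u_j)$. Here $u_J=0$ and
\[
u_{j+1}:=\min\big\{u\ge u_j+J^{-4}:\ |\hat T_{j+1}|\le\epsilon r_{j+1}^2\text{ on }\Omega(u)\big\}.
\]
As long as this is a chain, $\hat h$ is good by Proposition \ref{p:T}. Iterating \eqref{track} at most $J^{1+\theta}$ times gives $\|h-\hat h\|\le\exp(-cJ^{1+2\theta})$. By Cauchy's inequality and \eqref{defT}, a bound of the same form holds for $\beta_j-\hat\beta_j$ and $T_j-\hat T_j$ on $Z_{j-1}^1\cap\hat Z_{j-1}^1$. It is much smaller than $r_j^3$. Combining it with \eqref{incr}, we get on this set
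\[
|\hat T_j|\le\epsilon r_j^2\ \text{ at the points of } Z_{j+1},\qquad |T_j|\le\epsilon r_j^2\ \text{ at the points of }\hat Z_{j+1}.
\]
By (i), the two rules defining $u_j$ and $\rho_j$, and induction on $j$,
\begin{equation}\label{compare}
u_j\le\log\frac{\rho_J}{\rho_{j+1}}+C+(j-J)J^{-4},\qquad \rho_j\ge e^{-\phi(u_{j+1})}\rho_J-\sum_{J\le i<j}\mu_i .
\end{equation}
The first inequality gives $J^{-4}e^{-u_j}\rho_J\ge cJ^{-4}\rho_{j+1}$, which is much larger than $\mu_j$. By (ii), $\Omega(u_j+J^{-4})\subset\hat Z_j^1$. So we do have a chain for all $j\le J^{1+\theta}$.

\emph{Step 3: convexity.} Put $\Delta_j:=u_j-u_{j-1}$ and $F(u):=\log\big(\sup_{\Omega(u)}|\hat T_j|/\epsilon r_j^2\big)$. If $\Delta_j>J^{-4}$, then $F(u_j)=0$. By \eqref{incr},
\[
F(u_{j-1}+J^{-4})\le1+C\eta_j,\qquad F(u_{j+1})\le-1+C\eta_j .
\]
Convexity of $F$ gives $\Delta_{j+1}\ge(1-C\eta_j)\Delta_j-J^{-4}$. This is trivially true also when $\Delta_j=J^{-4}$. Hence $\Delta_j\ge(1-CJ^{-4\theta})\Delta_i-J^{-2}$ for $i\le j$. Averaging, for $2J<b\le J^{1+\theta}$,
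\[
u_{2J+1}\le(1+CJ^{-4\theta})\frac{J+1}{b-J}\,u_b+\frac CJ .
\]
Put $\lambda(J):=\log(\rho_J/\rho_{2J})$. By \eqref{compare},
\begin{equation}\label{key}
\lambda(J)\le\phi\Big((1+CJ^{-4\theta})\frac{J+1}{b-J}\Big(\log\frac{\rho_J}{\rho_{b+1}}+C\Big)+\frac CJ\Big)+\frac1J .
\end{equation}

First take $b=4J-1$. This gives $\lambda(2J)\ge(2-CJ^{-4\theta})\lambda(J)-C$, and so $2^{-p}\lambda(2^pJ)\ge c\lambda(J)-C$ for all $p$. The left side tends to $0$ as $p\to\infty$. Therefore $\lambda$ is bounded.

Next take $b=\lfloor J^{1+\theta}\rfloor$. Now $\log(\rho_J/\rho_{b+1})\le C\log J$, and \eqref{key} gives $\lambda(J)\le J^{-c}$ for large $J$. Summing over dyadic $J$ proves the lemma.
\end{proof}

\subsection{The nearby singular points}
We say that a real point $p_*=(x_*,X_*,t_*)$, with $x_*=(x'_*,z_*)$, is \emph{captured} at step $j$ if
\[
z_*\in Z_j^2,\quad |\xi_*|\le s_j/2,\quad |X_*-\gamma(x_*,t_j)|\le r_j,\quad |t_*-t_j-r_j^2|\le2\epsilon r_j^2,
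\]
where $\xi_*:=x'_*-\beta_j(z_*)$. Suppose that $p_*$ is singular and captured, and that $h$ is tame and represents the flow in the earlier steps. Then
\begin{equation}\label{time}
w(x_*,t_j)=t_*-t_j+o(r_j^2),\qquad X_*-\gamma(x_*,t_j)=o(r_j).
\end{equation}
Indeed, rescale by $r_j$ about $p_*$. By \eqref{est}, the slice at $t_j$ is close to a round cylinder on a large ball. By (F2), any limit of such flows is that shrinking cylinder, and it has density greater than $1$ at the limit of $p_*$. So this limit point lies on the axis at the extinction time, which is \eqref{time}.

\begin{lemma}\label{l:capt}
Let $h$ be as in Proposition \ref{p:cont}(b), and let $j$ be a sufficiently large long step. If $p_*$ is singular and captured at step $j$, then
\begin{equation}\label{capt}
|\xi_*|\le Cj^{1/4}r_j,\qquad t_*=T_j(z_*)+o(r_j^2),\qquad |DT_j(z_*)|\le Cj^{-3/4}r_j .
\end{equation}
\end{lemma}
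\begin{proof}
By \eqref{est}, \eqref{atcrit}, \eqref{time} and Cauchy's inequality, it suffices to show that
\[g:=|Dw(x_*,t_j)|\le j^{-3/4}r_j.\]
Suppose this fails for a sequence of such configurations with $j\to\infty$. Cauchy's inequality gives $g\le Cj^{-1/2}r_j$ and $|D^2w(x_*,t_j)|\le C/j$.

For $i>j$ continue the chain by boxes centered at $x_*$, with
\[
t_i:=t_*-r_i^2,\qquad \sigma_i:=(r_i/g)^{1/2}\le j^{3/8},
\]
for as long as $\sigma_i\ge\bar\sigma$. Suppose that $h$ is good at the steps before $i$. In step $l$ we have $|D^pE|\le C\sigma_l^{-2}s_l^{-p}$ at $x_*$. Summing over these steps,
\[
|Dw(x_*,t_i)-Dw(x_*,t_j)|\le Cg/\sigma_i,\qquad |D^2w(x_*,t_i)|\le C/j+C\sigma_i^{-4}.
\]
The point $p_*$ remains captured by \eqref{est} and \eqref{time}, so $w(x_*,t_i)=r_i^2(1+o(1))$. Since $L_i=\sigma_i^{1+6\theta}r_i$, \eqref{taylor} gives $w=r_i^2(1+o(1))$ on all of $\cD_i$. Thus $h$ is good at step $i$, and the chain continues until $\sigma_i$ reaches $\bar\sigma$.

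Now rescale by $g$ about $p_*$ and pass to a limit. The limit is an ancient flow with density greater than $1$ at the origin. For very negative $t$, the estimates above hold for it with $\sigma\asymp|t|^{1/4}$. On $|x|\le K|t|^{1/2}$, for any fixed $K$, they give
\[
\|\varphi\|+\big|w/|t|-1\big|\le C_K|t|^{-1/2},\qquad |A-A_{\infty}|\le C_K|t|^{-3/4}
\]
for a constant matrix $A_\infty$. They also give $|\gamma(0,t)|\le C\log|t|$ and $|Dw(0,t)|\ge\frac12$. So (F3) applies. The limit is not a cylinder, because $Dw\ne0$. Hence it is a bowl times a Euclidean factor, which has density at most $1$ everywhere. This is a contradiction.
\end{proof}

By \eqref{capt}, \eqref{time}, \eqref{est} and \eqref{incr}, such a point $p_*$ is also captured at a following long step $j+1$, provided that $z_*\in Z_{j+1}^2$ and $|T_{j+1}(z_*)-t_{j+1}-r_{j+1}^2|\le\epsilon r_{j+1}^2$. By (F1) and \eqref{lower}, all points close enough to the origin are captured at a fixed large step of the main chain. Hence \emph{a singular point near the origin stays captured in the main chain as long as $z_*\in Z_j^2$}.

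\subsection{Conclusion of the proof}
We first justify reading $o(1)$ as a limit at the origin. For large $j$, the germs of $\beta_j$ and $T_j$ at $0$ do not depend on $\bar\sigma,j_0,j_1$. Moreover $N$ is the lowest degree in which the Taylor coefficients of $T_j$ do not tend to zero. So $N$, $P$ and the asymptotic size of $\rho_j$ in Lemma \ref{l:finite} are also independent of these choices. We may therefore make $o(1)$ as small as we wish, at the cost of shrinking the neighborhood of the origin.

With $\beta_t:=\beta_j$ for $t_j\le t<t_{j+1}$, formula \eqref{profile} now follows from \eqref{wform}, \eqref{est} and Lemmas \ref{l:finite} and \ref{l:flat}. When $N=\infty$ we also use that $T_j\to0$ on $\DD(\rho_\infty)$, so that $T_j=O(j^{-4\theta}r_j^2)$ there by \eqref{incr}.

\emph{Suppose $N=\infty$.} On $\DD(\rho_\infty/2)$, \eqref{incr} shows that $\beta_j$ converges to a holomorphic map $\beta$, with error $O(s_j/j)$. At $x=(\beta(z),z)$, \eqref{est} shows that $\gamma$ converges to a holomorphic map $\Gamma(z)$, with error $O(r_j/j)$. It also shows that $A$ converges, $\varphi\to0$ and $w/|t|\to1$. So for real $z$, the point $(\beta(z),z,\Gamma(z),0)$ is a singularity modelled on $\R^k\times\Sp^m$.

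Conversely, a singular point near the origin is captured at all large steps. Letting $j\to\infty$ gives $x'_*=\beta(z_*)$, $X_*=\Gamma(z_*)$ and $t_*=0$. This proves (A).

\emph{Suppose $N<\infty$.} A singular point near the origin with $z_*=0$ is captured at all large steps, so it is the origin. Otherwise let $j$ be the last step with $|z_*|\le\rho_j/4$. By Lemma \ref{l:finite}, $|z_*|\asymp\rho_j\asymp r_j^{2/N}$, which is much larger than $s_j$. Since $|A|+|D\beta_j|=o(1)$, we get $|x'_*|+|X_*|=o(|z_*|)$. By \eqref{capt},
\begin{equation}\label{tstar}
t_*=P(z_*)+o(|z_*|^N).
\end{equation}

Suppose that $|DP(z_*)|\ge c_0|z_*|^{N-1}$ for singular points tending to the origin, with $c_0>0$. Put $g:=r_j^2/\rho_j$. Lemma \ref{l:finite} and Cauchy's inequality give
\[
|DT_j(z_*)|\ge cc_0g,\qquad |DT_j|\le Cg\ \text{ on }\DD(\rho_j/2).
\]
For a small fixed $\delta$, continue the chain after step $j$ by long steps with
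\[
t_i:=t_*-r_i^2,\qquad Z_i:=z_*+\DD(\delta r_i^2/g),
\]
for as long as $\delta r_i^2/g\ge10\mu_i$. By \eqref{incr} and Cauchy's inequality,
\[|DT_i-DT_j|\le C\delta^{-1}j^{-4\theta}g\quad\text{on } Z_i.\]
Together with \eqref{capt} at the previous step, this gives $|T_i-t_*|\le(C\delta+o(1))r_i^2\le\epsilon r_i^2$ on $Z_i$. So $h$ stays good and $p_*$ stays captured. At the last step $i$ we have $g\ge c\delta\, i^{-1/2-2\theta}r_i$ and $|DT_i(z_*)|\ge cc_0g/2$. For large $j$ this contradicts \eqref{capt}.

Therefore $DP(z_*)=o(|z_*|^{N-1})$. Euler's identity and \eqref{tstar} give $t_*=o(|z_*|^N)$. This proves (B). The two cases exclude each other because $DP\not\equiv0$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
When $d=1$, $P$ is a nonzero multiple of $z^N$, and (1) follows.

At a point of finite order, \eqref{cone} confines all parabolic blowups of $\mathcal S$ to an algebraic cone of dimension at most $d-1$ in one time slice. So for $s>d-1$, the $s$-dimensional Hausdorff content of $\mathcal S$ has density zero there. A set of positive content has points of positive upper density, and (2) follows.

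Spherical singularities are isolated, and so are those of nullity zero \cite{SWX1}. Thus (3) follows from (1) and the compactness of $\mathcal S$.

For (4), all singularities of a mean convex flow are spherical or cylindrical \cite{Wh2}. In $\R^4$ the nullity is at most two. A binary form has a nonzero real critical point exactly when it has a repeated real linear factor.
\end{proof}

\section{Proof of Propositions \ref{p:est} and \ref{p:T}}\label{s:est}

\subsection{Proof of Proposition \ref{p:est}}
We work on the union of the sets $\cD_i^q\times I_i$, $i\le j$, and increase $q$ finitely many times between $\frac12$ and $\frac34$. Put
\[
\mathsf d:=|RDA|+|R^2D^2A|+|R^2A_t|+\|RD\varphi\|+\|R^2D^2\varphi\|+\nu^3 .
\]
Tameness and Cauchy's inequality give $|DR|\le C\nu$, $|RD^2R|\le C\nu^2$ and $|R\gamma_t|\le C$, and then $\mathsf d\le C\nu$. By Appendix \ref{a:eq}, in $C^\alpha(\Sp^m)$,
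\begin{equation}\label{red}
R\gamma_t\cdot\omega+mEe_A+R^2\varphi_t=\cL_A\varphi+\mathcal K_A\Big(D^2w,\frac{Dw\otimes Dw}{w}\Big)+O\big((\|\varphi\|+|E|)\|\varphi\|\big)+O(\nu\|\varphi\|+\mathsf d).
\end{equation}
The constant in the first error term is dimensional. The maps $\cL_A$ and $\mathcal K_A$ are linear and depend holomorphically on $A$, with
\[
\cL_0=\Delta_\omega+2m,\qquad \mathcal K_0(Y_1,Y_2)=m\tr(Y_1-\tfrac12Y_2).
\]
Project \eqref{red} onto the harmonics of degree $0$, of degree $1$, and of higher degree. This gives
\begin{equation}\label{proj}
|E|+|R\gamma_t|+\big\||R|^2\varphi_t-\cL_0\varphi\big\|_{C^\alpha}\le C_1\epsilon\|\varphi\|+C(\nu^2+\mathsf d).
\end{equation}
In particular $|w|_t=-1+O(\epsilon)$.

Fix $x$. Let a prime denote the value at an earlier time $t'\in I_i$, where $t\in I_j$. Then $|w'|\le Ce^{j-i}|w|$, and the condition on $s_j$ gives
\begin{equation}\label{slow}
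\nu'\le C\nu\,|w'/w|^{\kappa}.
\end{equation}
On harmonics of degree at least $2$ we have $\cL_0\le-2$. Use the time variable $\int dt/|R|^2$ and the Schauder estimate for data that are H\"older in space and bounded in time \cite{Br,Lo}. The term $C_1\epsilon\|\varphi\|$ in \eqref{proj} can be absorbed, and we obtain
\[
\|\varphi(t)\|\le C\Big|\frac{w}{w(t_{j_0})}\Big|^{\frac1{3m}}\|\varphi(t_{j_0})\|+C\sup_{t'\le t}\Big|\frac w{w'}\Big|^{\frac1{3m}}(\nu^2+\mathsf d)(t').
\]
Here and below, the contribution of the initial time is negligible by Proposition \ref{p:cont}(a).

Suppose that $\mathsf d\le C\nu^p$ with $p=1$ or $2$. Since $2\kappa<1/(3m)$, \eqref{slow} and \eqref{proj} give
\[
\|\varphi\|+|E|+|R\gamma_t|\le C\nu^p .
\]
On a slightly smaller domain, Cauchy's inequality then gives
\[
\|RD\varphi\|+\|R^2D^2\varphi\|+|R^2A_t|\le C\nu^{p+1},\qquad |DA_t|\le C\nu^{p+2}|R|^{-3}.
\]
Integrating the last bound in time, with \eqref{slow} and $4\kappa<\frac12$, we get $|RDA|\le C\nu^{p+2}$. One more use of Cauchy's inequality gives $\mathsf d\le C\nu^{p+1}$.

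Applying this with $p=1$ and then $p=2$, we obtain $\mathsf d\le C\nu^3$ and the second and third bounds in \eqref{est}. The total variation of $A$ in time is at most $C\sum_i\sigma_i^{18\theta-3}=o(1)$. Finally $|D^3w_t|\le C\nu^2s_i^{-3}$ in step $i$. So
\[
|D^3w|\le C\nu^2r_j^2s_j^{-3}\sum_{i\le j}e^{(5\kappa-1/2)(j-i)},
\]
and the sum is bounded. \qed

\subsection{Proof of Proposition \ref{p:T}}
For $j=j_1$, the existence of $\beta_{j_1+1}$, its size, and the first part of \eqref{atcrit} follow from \eqref{start}, \eqref{est} and Cauchy's inequality. Now let $j>j_1$ and argue by induction. Summing the earlier increments gives $|D\beta_j|=o(1)$ on $Z_j^{1/8}$.

Fix $z\in Z_j^1$ and $x=(\beta_j(z),z)$. Near $x$ we have $\nu\asymp j^{-1/2}$, so
\begin{equation}\label{cau}
|D^pE|\le Cj^{-1}s_j^{-p},\qquad |D^{3+p}w|\le Cj^{-1}r_j^2s_j^{-3-p}.
\end{equation}
Hence for $t\in I_j$ we have $|D'w(x,t)|\le Cr_j^2/(js_j)$. Also $D'^2w=j^{-1}(I+o(1))$ on $|\xi|\le\epsilon s_j/2$. So there is a unique critical point $\beta_{j+1}(z)$ at time $t_{j+1}$. It is holomorphic in $z$ and satisfies the first bound in \eqref{incr}.

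The function $w(\beta_j(z),z,t)$ is $O(r_j^2)$ on $Z_j^{1/2}$. Apply Cauchy's inequality to it, and differentiate the identity $D'w(\beta_j(z),z,t_j)=0$. This gives, at $x$,
\begin{equation}\label{grad}
|Dw|\le Cr_j^2/\mu_j,\qquad D_zD'w=o(1/j).
\end{equation}

\emph{The Hessian.} Since $A=o(1)$, the mean value of \eqref{red} reads
\[
E=\tr D^2w-\frac{Dw\cdot Dw}{2w}+o(1/j)\quad\text{near }x .
\]
Differentiate twice in $x'$, and use \eqref{cau}, \eqref{grad} and $s_j^2=jr_j^2$. For $Q:=D'^2w(x,t)$ we get
\[
Q_t=-Q^2/w+o(j^{-2}r_j^{-2}).
\]
Thus $Q^{-1}+I\log w$ changes by $o(1)$ during $I_j$. By \eqref{cau}, it changes by $O(1/j)$ when $\beta_j(z)$ is replaced by $\beta_{j+1}(z)$. These errors depend only on the inductive bound $|jQ-I|\le\frac12$. We sum them from $j_1$, using $-\log w=j+O(1)$, and obtain $Q^{-1}=j(I+o(1))$. This closes the induction for the first part of \eqref{atcrit}.

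\emph{The normal form.} Put $V:=(\varphi,D^2w)$, so that $V=O(1/j)$. At $x$, \eqref{grad} gives $|Dw|^2/|w|\le C\eta_j$. By \eqref{red} and \eqref{cau},
\[
E=\mathcal M_AV+O(\eta_j),\qquad wV_t=\mathcal B_AV+O(\eta_j).
\]
Here $\mathcal M_A$ and $\mathcal B_A$ are linear and holomorphic in $A$, and $\mathcal B_0=(\cL_0/2m,0)$. For small $A$, the operator $1-\mathcal B_A$ is invertible from $C^{2,\alpha/2}$ to $C^{\alpha/2}$ in the component $\varphi$, and so on pairs $V$. Put $\mathcal N_A:=\mathcal M_A(1-\mathcal B_A)^{-1}$, and define
\begin{equation}\label{defT}
\mathsf T:=t+w+w\,\mathcal N_AV,\qquad T_i(z):=\mathsf T(\beta_i(z),z,t_i).
\end{equation}
This gives the second part of \eqref{atcrit}. Using \eqref{est} for $A_t$, we find at $x$
\[
\mathsf T_t=E-\mathcal N_A(1-\mathcal B_A)V+O(\eta_j)=O(\eta_j).
\]
Replacing $\beta_j(z)$ by $\beta_{j+1}(z)$ changes $\mathsf T$ by $O(r_j^2/j^2)$. This proves \eqref{incr}.

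Finally, expand $w$ in $\xi$ about the critical point. By \eqref{est} the cubic remainder is $O(j^{5\theta-1}r_j^2)$, and \eqref{wform} follows. On $\cD_{j+1}$ we have
\[
\frac{\big|\xi\cdot\xi-|\re\xi|^2\big|}{2(j+1)}\le\tfrac34\epsilon\,\bar w_{j+1}.
\]
Together with \eqref{est}, this gives the last assertion. \qed

\section{Proof of Propositions \ref{p:cont} and \ref{p:approx}}\label{s:cont}
Both proofs solve \eqref{eq} along a \emph{contour} $\Phi$, a map from a region of $\R^k$ to $\C^k$ with $D\Phi$ close to $I$. We write $\cF_\Phi$ for the operator obtained from $\cF$ by the change of variables $x=\Phi(a)$.

Let $\varrho$ be a function on $\R^k$ with $\inf\varrho>0$ and $\varrho^{p-1}|D^p\varrho|\le\delta$ for $1\le p\le4$. On a time interval $[0,\mathsf t]$ with $2m\mathsf t\le0.7\inf\varrho^2$, put
\[
\bar R:=(\varrho^2-2mt)^{1/2},\qquad \cL:=\Delta_a+\bar R^{-2}(\Delta_\omega+m).
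\]
We use the scale-invariant norms
\[
|v|_a:=\varrho(a)^{-1}\|v(a+\varrho(a)\,\cdot\,,\cdot)\|_{C^{2,\alpha}(B_1\times\Sp^m)},\qquad
|f|'_a:=\varrho(a)\|f(a+\varrho(a)\,\cdot\,,\cdot)\|_{C^{\alpha}(B_1\times\Sp^m)} .
\]
A function $H$ on the contour is \emph{$\delta$-round} at $(a,t)$ if two conditions hold:
\begin{itemize}
\item $|H-\bar R-\mathsf c\cdot\omega|_a\le\delta$ for some constant vector $\mathsf c$;
\item $|D\Phi-I|+\sum_{p=2}^5\varrho^{p-1}|D^p\Phi|\le\delta$ on $B(a,\varrho(a))$.
\end{itemize}

\begin{lemma}\label{l:solve}
There are dimensional constants $\delta_0,C_1$ such that the following hold for $\delta\le\delta_1\le\delta_0$.

(a) Let $0\le\chi\le1$ and $\varrho|D\chi|\le1$. Let $g$ be $\delta$-round at $t=0$ on $\supp\chi$, and let $\sup|f|'_a\le\delta$. With $H:=g+\bar R-\varrho+v$, the problem
\begin{equation}\label{cut}
v_t-\cL v=\chi\big(\cF_\Phi[H]-\bar R_t-\cL v\big)+f,\qquad v|_{t=0}=0,
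\end{equation}
has a solution with $\sup|v|_a\le C_1\delta$. It is the only solution with $\sup|v|_a\le C_1\delta_0$, and its dependence on $(\Phi,g)$ is holomorphic and Lipschitz.

(b) Suppose that $H_t=\cF_\Phi[H]$ on $B(a,4\varrho(a))$, and that $H$ is $\delta_1$-round there at all times and $\delta$-round at $t=0$. Then $H$ is $C_1(\delta+\delta_1^2+\mathsf t/\varrho(a)^2)$-round at $a$ at all times.

(c) Let $H_1,H_2$ be $\delta_0$-round solutions of $H_t=\cF_\Phi[H]$ on $B(0,L)$ that agree at $t=0$. Let $\varrho_+$ be the maximum of $\varrho$ on this ball, and suppose $L\ge C_1\varrho_+$. Then
\[
\|(H_1-H_2)(0,\cdot,t)\|\le C\varrho_+(\varrho_+L/\mathsf t)^3\exp(-cL^2/\mathsf t).
\]
\end{lemma}
The lemma is proved in Appendix \ref{a:lin}. We write $\Theta_j(\xi,z):=(\beta_j(z)+\xi,z)$.

\subsection{Proof of Proposition \ref{p:cont}(b)}
Let $i_0:=j$ if step $j$ is a box, and $i_0:=j_1$ otherwise. For $i_0\le i\le j$ write $Z_i=z_i+\DD(\rho_i)$. Fix a point $\Theta_j(a_*+\mathrm ib)\in\cD_j^{1/2}$, with $a_*,b$ real. We will extend $\lambda\mapsto h(\Theta_j(a_*+\lambda),\cdot,t)$, for $t\in I_j$, holomorphically from small real $\lambda$ to a thin convex neighborhood $\Lambda\subset\C^k$ of the segment $[0,\mathrm ib]$. These extensions patch together, because the domain is a union of such vertical segments and the extensions agree at real points.

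\emph{Step 1: the contours.} Write $a=(a',a'')\in\R^\ell\times\R^d$. In step $i$ we use the scale function
\[
\varrho_i(a)^2:=2m\Big(r_i^2+\frac{|a'|^2}{2\log\big(e^{j_0/2}+(r_i^2+|a'|^2)^{-1}\big)}\Big).
\]
It varies slowly, with $\delta=o(1)$. For $|a'|\le L_i$, $\varrho_i^2$ equals $2m(r_i^2+|a'|^2/2i)(1+o(1))$.

Fix a smooth convex function $\mathsf m$ with $\mathsf m=\frac32$ on $[0,1]$ and $\mathsf m(u)=u$ for $u\ge2$. Put $\varsigma_i(a'):=10^{-3}s_i\,\mathsf m(|a'|/s_i)$. Then $\varsigma_i$ is nonincreasing in $i$, $\varrho_i=o(\varsigma_i)$, and $\varsigma_i\le\mu_i/100$ for $|a'|\le L_i$. Let $\chi_i(a')$ be a cutoff at scale $L_i$, equal to $1$ for $|a'|\le0.88L_i$ and to $0$ for $|a'|\ge0.89L_i$. Let
\[
\psi(a''):=\min\Big\{1,\ \frac{(\rho_j-0.4\mu_j-|a''-z_j|)_+}{\rho_j-0.45\mu_j-|a''_*-z_j|}\Big\}.
\]
Let $\psi_i(a)$ be $\chi_{i_0}(a')$ times the mollification of $\psi$ with radius $\varsigma_i(a')$. With $z:=a''+\lambda''\psi_i(a)$, define
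\[
\Phi^i_\lambda(a):=\Big(a'+\lambda'\psi_i(a)+\beta_{i_0}+\sum_{i_0<p\le i}\chi_p(a')(\beta_p-\beta_{p-1})(z),\ z\Big)
\]
on a neighborhood of
\[U_i:=\{|a'|<0.92L_{i_0},\ |a''-z_j|<\rho_j-0.4\mu_j+4\varsigma_i(a')\}.\]

Where $\chi_p\ne0$ we have $z\in Z_p^{1/4}$, because $|b''|\psi(a'')\le\epsilon(\rho_j-0.4\mu_j-|a''-z_j|)_+$. So the formula makes sense. We also have $|\lambda||D\psi_i|\le C_2\epsilon$, and $\sum_p\sup|\beta_p-\beta_{p-1}|/L_p=o(1)$ by Proposition \ref{p:T}. Since $\varrho_i=o(\varsigma_i)$, the contour satisfies the derivative bounds for $C_2\epsilon$-roundness, after increasing $C_2$. It is real for real $\lambda$, and it is independent of $\lambda$ outside $\supp\psi_i$. Moreover $\Phi^j_\lambda(a_*)=\Theta_j(a_*+\lambda)$.

Call $a\in U_i$ \emph{near} at step $i$ if $|a'|<0.92L_i$. In that case $\Phi_\lambda^i$ maps $B(a,10\varrho_i(a))$ into $\cD_i^{1/4}$. Since $h$ is good at step $i$, the function $h(\Phi^i_\lambda,\cdot,t_i)$ is $C_2\epsilon$-round on $B(a,4\varrho_i(a))$.

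All points are near at step $i_0$. If $a$ is not near at step $i$, let $i'<i$ be the last step at which it is. Then $|a'|\ge0.92L_{i'+1}$, which is much larger than $s_{i'}$. On $B(a,10\varrho_{i'}(a))$ it follows that, for all $p\ge i'$,
\begin{equation}\label{far}
\Phi^p_\lambda=\Phi^{i'}_\lambda,\qquad \varrho_p=\varrho_{i'}(1+o(1)),\qquad t_{j+1}-t_{i'}=o(\varrho_{i'}^2).
\end{equation}

\emph{Step 2: the real flow.} At a real point of $\cD_i^{1/4}$, goodness and Cauchy's inequality show that $M_{t_i}$ is $o(1)$-close to a round cylinder, on a ball whose radius is a large multiple of $R$. Apply (F2) from time $t_i$ at near points, and from time $t_{i'}$ at the others. It shows that the real flow is a smooth tube over a neighborhood of $\Phi^i_0(U_i)$ during $I_i$, and that $h\circ\Phi_0^i$ is $C_2\epsilon$-round there.

By comparison with shrinking spheres, $M_t$ stays within $C_2r_j$ of $M_{t_j}$ during $I_j$. So no other part of the flow enters the region in the definition of representing, and $h$ represents the flow on $\cD_j^{1/2}$.

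\emph{Step 3: induction on $i$.} We claim that $h\circ\Phi^i_\lambda$ extends holomorphically to $\lambda\in\Lambda$, for $a\in U_i$ and $t\in I_i$, and that the extension is $C_3\epsilon$-round.

First consider the data $g_\lambda:=h(\Phi^i_\lambda,\cdot,t_i)$. At near points it is holomorphic and $C_2\epsilon$-round by Step 1. At the other points it is holomorphic by the induction hypothesis and \eqref{far}. The two definitions agree on overlaps by the identity theorem. At a point that is not near, apply Lemma \ref{l:solve}(b) on $[t_{i'},t_i]$. It shows that $g_\lambda$ is round with constant
\[
C_1\big(C_2\epsilon+4(C_3\epsilon)^2\big)+o(1)\le2C_1C_2\epsilon ,
\]
if $\epsilon$ is small. This bound does not involve $C_3$, so no loss accumulates from step to step.

Choose cutoffs $\chi,\tilde\chi$ supported in $U_i$ and varying slowly at scale $\varrho_i$, with $\chi=1$ near $\supp\psi_i$ and $\tilde\chi=1$ near $\supp\chi$. For small real $\lambda$, the function
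\[
v_\lambda:=\tilde\chi\,(h\circ\Phi^i_\lambda-g_\lambda-\bar R+\varrho_i)
\]
solves \eqref{cut} with $f:=(1-\chi)(\partial_t-\cL)v_\lambda$. This $f$ does not depend on $\lambda$. By Step 2, both $v_\lambda$ and $f$ are $O(\epsilon)$, with dimensional constants.

Lemma \ref{l:solve}(a) now solves \eqref{cut} for all $\lambda\in\Lambda$. The solution is holomorphic in $\lambda$, and by uniqueness it equals $v_\lambda$ for small real $\lambda$. This gives the extension where $\tilde\chi=1$. Outside $\supp\psi_i$ the extension is just the real flow. The claim follows, with a dimensional constant $C_3$.

Take $i=j$ and $a=a_*$. Roundness gives the bounds required for tameness, with a dimensional $C_0$. Equation \eqref{eq} holds by the identity theorem. \qed

\subsection{Proof of Proposition \ref{p:cont}(a)}
Rescale so that $t_{j_0}=-1$, and put $K:=10\bar\sigma^2$. As $j_0\to\infty$, $v:=h-\sqrt{2m|t|}$ tends to zero smoothly on compact subsets of $\R^k\times\Sp^m\times[-2,-1]$.

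Choose a cutoff $\psi$ equal to $1$ on $B_K$, with derivatives much smaller than $1/K$. Use the moving contours $\Phi_\lambda(a,t)=a+(t+2)\lambda\psi(a)$, for $|\lambda|\le K$. Cut off the equation as in Step 3 above. For real $\lambda$, $\tilde\chi\,v\circ\Phi_\lambda$ then solves a parabolic problem that is holomorphic in $\lambda$. Its initial value and source are independent of $\lambda$, and they tend to zero as $j_0\to\infty$.

For zero data the solution is zero. The linearization at zero is a small perturbation of $\partial_t-\cL$, plus bounded first order terms. So it is invertible, uniformly for $|\lambda|\le K$. The implicit function theorem gives a solution that is holomorphic in $\lambda$ and tends to zero as $j_0\to\infty$. By uniqueness it agrees with $\tilde\chi\,v\circ\Phi_\lambda$ for small real $\lambda$. Its value at $a=0$, $t=-1$ is the required extension. \qed

\subsection{Proof of Proposition \ref{p:approx}}
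In this proof $\Theta:=\hat\Theta_j$, and $\mathsf e$ denotes any bound of the form $\exp(-cj^{1+2\theta})$. Such bounds absorb factors $e^{Cj}$. Let $\pi:\R^k\to B(0,L_j/20)$ be a smooth map at scale $L_j$, equal to the identity on $B(0,L_j/40)$. For $\zeta=(\xi,z)$ with $\Theta(\zeta)\in\hat\cD_j^{1/4}$, put
\[
\Phi^\zeta(a):=a-\pi(a)+\Theta(\zeta+\pi(a)),\qquad g^\zeta(a):=\hat h(\Theta(\zeta+\pi(a)),\cdot,t_j).
\]
These data are $C_2\epsilon$-round on all of $\R^k$, for the scale $\varrho^2=2m(r_j^2+|\re\xi+\pi'(a)|^2/2j)$, where $\pi'$ is the $\R^\ell$ component of $\pi$. Lemma \ref{l:solve}(a), with $\chi=1$ and $f=0$, gives a solution $H^\zeta$ of $H_t=\cF_{\Phi^\zeta}[H]$ on $I_j$. It is holomorphic in $\zeta$, because one scale function serves for all nearby $\zeta$. Define
\[
\hat h(\Theta(\zeta),\cdot,t):=H^\zeta(0,\cdot,t).
\]
Roundness gives the bounds on $\varphi$ and $w$ required for tameness. It remains to bound $A$ and the error in the equation.

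Let $\Theta(\zeta)\in\hat\cD_j^{1/2}$, and let $b$ be real with $|b|\le r_j$. On $B(0,L_j/50)$, the functions $H^\zeta(b+\cdot)$ and $H^{\zeta+b}$ solve the same equation with the same initial values. Since $L_j^2/r_j^2=j^{1+2\theta}$, Lemma \ref{l:solve}(c) shows that
\[
\Xi(b):=H^\zeta(b)-\hat h(\Theta(\zeta+b))\quad\text{satisfies}\quad \|\Xi(b)\|\le\mathsf e .
\]
The data $\Phi^\zeta,g^\zeta$ are smooth in $a$. Applying the Lipschitz dependence to their translates bounds $D_aH^\zeta$ in $C^{2,\alpha}$ by $e^{Cj}$. Cauchy's inequality gives the same bound for the derivative of the second term of $\Xi$. Interpolation in $b$ now yields
\[
\|D_b\Xi(0)\|_{C^{1,\alpha}(\Sp^m)}+\|D_b^2\Xi(0)\|_{C^\alpha(\Sp^m)}\le\mathsf e .
\]
Thus $\hat h$ inherits from $H^\zeta$ the bound $|D\hat h|\le C_3\epsilon$, and it solves \eqref{eq} up to an error $\mathsf e$ in $C^\alpha$. So $\hat h$ is tame.

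For \eqref{track}, let $\Theta(\zeta)\in\cD_j^{3/4}\cap\hat\cD_j^{3/4}$. The points $\Theta(\zeta+\pi(a))$ then lie in $\cD_j^{1/2}$, with a margin $cs_j$. Let $H$ be the solution on the same contour with $h$ in place of $\hat h$ in the initial data. Lipschitz dependence and Cauchy's inequality bound $\|(H-H^\zeta)(0)\|$ by the first term in \eqref{track}. On $B(0,L_j/50)$, the function $h\circ\Phi^\zeta$ is a $\delta_0$-round solution with the same initial values as $H$. So Lemma \ref{l:solve}(c) gives $\|H(0)-h(\Theta(\zeta))\|\le\mathsf e$. \qed

\appendix
\section{Derivation of Equations \eqref{eq} and \eqref{red}}\label{a:eq}
The hypersurface is parametrized by $(x,h\omega+\nabla h)$. Its outward unit normal is $(-Dh,\omega)/W$, where $W^2=1+|Dh|^2$, and its normal velocity is $h_t/W$. The induced metric is
\[
(\delta_{ij}+h_ih_j)\,dx^idx^j+|B\,d\omega+\nabla h_i\,dx^i|^2 .
\]
The diagonal blocks of its inverse are $G^{ij}$ and $B^{-1}(I+G^{ij}\nabla h_i\otimes\nabla h_j)B^{-1}$. The second fundamental form is block diagonal, with blocks $-h_{ij}/W$ and $B/W$. Taking the trace gives \eqref{eq}.

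To obtain \eqref{red}, write
\[
R\cF[h]=RG^{ij}h_{ij}-\mathcal J(B/R,Dh),\qquad \mathcal J(\mathsf B,\mathsf u):=\tr\mathsf B^{-1}\big(I+G^{ij}(\mathsf u)\nabla\mathsf u_i\otimes\nabla\mathsf u_j\big).
\]
From \eqref{dec},
\[
Dh=A^T\omega+e_ADR+O(\nu\|\varphi\|+\mathsf d),\qquad RD^2h=e_ARD^2R+O(\nu\|\varphi\|+\mathsf d),
\]
\[
Rh_t=R\gamma_t\cdot\omega+m(E-1)(e_A+\varphi)+R^2\varphi_t+O(\mathsf d).
\]
A tilted shrinking cylinder solves \eqref{eq}. So $\mathcal J=me_A$ when $\varphi=0$ and $\mathsf u=A^T\omega$. This holds for real $A$, and hence for small complex $A$.

There is no term linear in $DR$. Indeed, with $e=(1+\mathsf u\cdot\mathsf u)^{1/2}$ we have
\[G^{ij}d\mathsf u_id\mathsf u_j=d\mathsf u\cdot d\mathsf u-de^2.\]
For a constant vector $p$, this form is unchanged to first order by $\mathsf u\mapsto\mathsf u+ep$, which sends $e$ to $e+p\cdot\mathsf u$.

Taylor expansion now gives \eqref{red}, after we substitute
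\[
DR\otimes DR=\frac{m\,Dw\otimes Dw}{2w},\qquad RD^2R=mD^2w-DR\otimes DR .
\]
When $A=0$ and $\mathsf u$ is independent of $\omega$, we have $\mathcal J=m-(\Delta_\omega+m)\varphi+O(\|\varphi\|^2)$. This gives the stated $\cL_0$ and $\mathcal K_0$.

\section{Proof of Lemma \ref{l:solve}}\label{a:lin}
The operator $\cL$ has real coefficients. For a large dimensional $C_2$, the function $\varrho\,e^{C_2t/\mathsf t}$ is a supersolution of $(\partial_t-\cL)v=1/\varrho$. The maximum principle and the Schauder estimates of \cite{Br,Lo} show that the solution of $(\partial_t-\cL)v=f$, $v|_{t=0}=0$, satisfies
\[\sup|v|_a\le C_3\sup|f|'_a.\]

Put $\mathcal R(v):=\cF_\Phi[g+\bar R-\varrho+v]-\bar R_t-\cL v$. The operator $\cF_\Phi$ is unchanged when a fixed function $\mathsf c\cdot\omega$ is added to its argument. It is analytic in the scale-invariant $2$-jet, and its linearization at the round cylinder is $\cL$. Hence $\mathcal R$ is holomorphic, with
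\[
|\mathcal R(v)|'_a\le C_3(\delta+|v|_a^2),\qquad |\mathcal R(v)-\mathcal R(\tilde v)|'_a\le C_3(\delta+|v|_a+|\tilde v|_a)\,|v-\tilde v|_a .
\]
Part (a) follows from the contraction mapping principle.

For (b), let $g:=H|_{t=0}$ and $v:=H-g-\bar R+\varrho$. Then $|v_t|\le C_3/\varrho$, so $|v|\le C_3\mathsf t/\varrho$ and $|v|_a\le C_3(\delta_1+\mathsf t/\varrho^2)$. Now apply the interior Schauder estimate to $(\partial_t-\cL)v=\mathcal R(v)$, whose initial value is zero.

For (c), the difference $v:=H_1-H_2$ solves $(\partial_t-\cL)v=\mathcal Ev$. Here $\mathcal E$ is a second order operator whose coefficients are $O(\delta_0)$ in the scale-invariant $C^\alpha$ norm. Let $\mathsf l\le\sqrt{\mathsf t}$, and let $\chi$ be a cutoff supported in $B(0,L)$ and equal to $1$ on $B(0,L/2)$. Put
\[
\tilde v:=\chi\, v\,\exp\big(-(1+|a|^2/\mathsf l^2)^{1/2}-C_*t/\mathsf l^2\big).
\]
We measure H\"older norms at the length $\mathsf l$, in the metric $da^2+\varrho^2d\omega^2$. For a large dimensional $C_*$, the conjugate of $\cL$ by this weight, including the time factor, has bounded coefficients at this length and zeroth order coefficient at most $-\mathsf l^{-2}$. So the maximum principle and the Schauder estimate hold for it with dimensional constants, uniformly in time. The conjugate of $\mathcal E$ can be absorbed. The commutator with $\chi$ contributes at most $C\varrho_+e^{-L/2\mathsf l}$. Therefore
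\[
\|v(0,\cdot,t)\|\le C\varrho_+(\varrho_+/\mathsf l)^3\exp\big(C_*\mathsf t/\mathsf l^2-L/2\mathsf l\big).
\]
The choice $\mathsf l=4C_*\mathsf t/L$ proves (c). \qed

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).
\bibitem{AV} S. Angenent and J. Vel\'azquez, Degenerate neckpinches in mean curvature flow, \emph{J. Reine Angew. Math.} 482 (1997).
\bibitem{BL} R. Bamler and Y. Lai, The PDE-ODI principle and cylindrical mean curvature flows, arXiv:2512.25050.
\bibitem{Br} A. Brandt, Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle, \emph{Israel J. Math.} 7 (1969).
\bibitem{CM15} T. Colding and W. Minicozzi, Uniqueness of blowups and \L ojasiewicz inequalities, \emph{Ann. of Math.} 182 (2015).
\bibitem{CM16} T. Colding and W. Minicozzi, The singular set of mean curvature flow with generic singularities, \emph{Invent. Math.} 204 (2016).
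\bibitem{FHW} H. Fang, Y. Han and Z. Wang, Structure of singular sets for mean convex mean curvature flows, arXiv:2612.28123.
\bibitem{G} Z. Gang, On the non-degenerate and degenerate generic singularities formed by mean curvature flow, arXiv preprint, February 2021.
\bibitem{GNZ} T. Ghoul, V. T. Nguyen and H. Zaag, Refined regularity of the blow-up set linked to refined asymptotic behavior for the semilinear heat equation, arXiv:1610.05722.
\bibitem{HV} M. Herrero and J. Vel\'azquez, Blow-up behaviour of one-dimensional semilinear parabolic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).
\bibitem{INS} T. Ilmanen, A. Neves and F. Schulze, On short time existence for the planar network flow, \emph{J. Differential Geom.} 111 (2019).
\bibitem{Lo} L. Lorenzi, Optimal Schauder estimates for parabolic problems with data measurable with respect to time, \emph{SIAM J. Math. Anal.} 32 (2000).
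\bibitem{SWX1} A. Sun, Z. Wang and J. Xue, Passing through nondegenerate singularities of mean curvature flows, arXiv preprint, 2025.
\bibitem{SWX2} A. Sun, Z. Wang and J. Xue, Regularity of cylindrical singular sets of mean curvature flow, arXiv:2509.01707.
\bibitem{SX} A. Sun and J. Xue, Mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy, arXiv:2210.00419.
\bibitem{Ts} R. Tsiamis, Mean curvature flows with prescribed singular sets, arXiv:2604.14139.
\bibitem{Wh} B. White, A local regularity theorem for mean curvature flow, \emph{Ann. of Math.} 161 (2005).
\bibitem{Wh2} B. White, The nature of singularities in mean curvature flow of mean-convex sets, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{Za} H. Zaag, Determination of the curvature of the blow-up set and refined singular behavior for a semilinear heat equation, \emph{Duke Math. J.} 133 (2006).
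\end{thebibliography}
\end{document}
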